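# Every separable weak Hilbert space has a basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable weak Hilbert space has a Schauder basis, with basis constant controlled by the weak Hilbert constant. Together with a theorem of Mankiewicz and Tomczak-Jaegermann, this characterizes weak Hilbert spaces by basis constants. The main step shows that an $n$-dimensional weak Hilbert space has a uniformly Euclidean subspace of codimension $n^\varepsilon$. This also answers questions of Johnson–Pisier and Johnson–Naor. Finally, the $n$-dimensional subspaces of a weak Hilbert space are at distance $O((\log\log n)^\alpha)$ from Euclidean space for some $\alpha<1$, and no smaller range of exponents suffices.

## 1. Introduction

All spaces are real. Write $d(E)$ for the Banach–Mazur distance from $E$ to $\ell_2^{\dim E}$, and put
$$d_n(X)=\sup\{d(E):E\subset X,\ \dim E\le n\}.$$

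Following Pisier [P1], $X$ is a *weak Hilbert space* if there are $\delta,C>0$ such that every finite-dimensional $E\subset X$ has a subspace $H$ that is $C$-complemented in $X$, with $\dim H\ge\delta\dim E$ and $d(H)\le C$. Equivalently,
$$w(X)=\sup\bigl\{|\det(f_i(x_j))_{i,j\le n}|^{1/n}: n\ge1,\ x_j\in B_X,\ f_i\in B_{X^*}\bigr\}<\infty .$$
The constant $w$ does not increase on passing to subspaces, quotients or duals.

### Previous results

Whether every separable weak Hilbert space has a basis is a long-standing problem; see for instance [ACK, §1]. The best results I know of are the following.

- Pisier proved the approximation property and the bound $d_n(X)=O(\log n)$. Johnson proved that weak Hilbert spaces are reflexive and asymptotically Hilbertian. See [P1, P2].
- Maurey and Pisier proved that separable weak Hilbert spaces have finite-dimensional decompositions (see [ACK]).
- Nielsen and Tomczak-Jaegermann [NT] obtained bases for subspaces of quotients of separable weak Hilbert *lattices*.
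- Johnson and Pisier [JP] proved that each $n$-dimensional subspace is fixed pointwise by an operator of bounded norm and rank $O(n)$. They asked whether rank $n+o(n)$ is possible [JP, Problem 3.4].
- In the converse direction, Mankiewicz and Tomczak-Jaegermann [MT, Theorems 4.3 and 5.1] proved that $X$ is weak Hilbert if its finite-dimensional quotients of subspaces have uniformly bounded basis constants.

Johnson and Naor call $X$ *$h$-Hilbertian* if every $n$-dimensional subspace splits, with uniformly bounded projections, into a part of dimension $O(h(n))$ and a uniformly Euclidean part. They asked whether every weak Hilbert space is $\log$-Hilbertian, or even $h$-Hilbertian for some $h(n)=o(n)$ [JN, §4].

### New results

**Theorem A.** For every $W$ there is $K$ such that every separable Banach space $X$ with $w(X)\le W$, of finite or infinite dimension, has a Schauder basis $(e_i)$ with basis constant at most $K$ and
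$$d_n\bigl(\overline{\operatorname{span}}\{e_i:i>n\}\bigr)\le K\qquad\text{for all }n.\tag{1}$$

**Corollary B.** For a separable Banach space $X$, the following are equivalent.

1. $X$ is a weak Hilbert space.
2. All quotients of subspaces of $X$ have bases, with uniformly bounded basis constants.
3. The finite-dimensional quotients of subspaces of $X$ have uniformly bounded basis constants.
4. $X$ has a basis satisfying (1) for some $K$.

**Theorem C.** For every $W$ and $0<\varepsilon<1$ there is $K$ with the following property. Let $w(X)\le W$, and let $E\subset X$ have dimension $n$.

(a) There is a projection $Q$ on $E$ with $\operatorname{rank}Q\le n^\varepsilon$, $\|Q\|\le K$ and $d(\ker Q)\le K$.

(b) $E$ lies in the range of a projection on $X$ of norm at most $K$ and rank at most $n+n^\varepsilon$.

**Theorem D.** (a) For every weak Hilbert space $X$ there is $\alpha<1$ such that $d_n(X)=O((\log\log n)^\alpha)$.

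(b) For every $0<\alpha<1$ there are a weak Hilbert space $X$ and $c>0$ such that $d_n(X)\ge c(\log\log n)^\alpha$ for all large $n$. This space is not $h$-Hilbertian for any $h(n)=n^{o(1)}$.

Thus the Johnson–Pisier question and the $o(n)$ question of Johnson and Naor have positive answers, while the logarithmic question has a negative answer. Moreover, a space satisfying the Johnson–Lindenstrauss lemma has $d_n\le 2^{2^{O(\log^*n)}}$ [JN, Theorem 1.1]. So a weak Hilbert space can fail that lemma.

The main new ingredient is an invariance principle, proved in §3. Take two random vectors in a finite-dimensional weak Hilbert space $E$ with the same, well spread, covariance. Their mean square norms then agree up to a power of $\log d(E)$. By convexity, removing few dimensions replaces $d(E)$ by a power of $\log d(E)$, and this step can be iterated.

## 2. Tools

We write $\gamma_2$ for the norm of factorization through Hilbert space, $\nu$ for the nuclear norm, $s_j$ for singular values, and $S_p$ for Schatten classes. We use John's bound $d(E)\le\sqrt{\dim E}$, the convention $d(\{0\})=1$, and the following known facts.

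**(F1)** [P1, P2] The two definitions in §1 are equivalent, with constants controlling each other. Weak Hilbert spaces are reflexive.

**(F2)** [JP, §1] There is $C=C(W)$ such that, if $w(X)\le W$ and $F\subset X$ is finite-dimensional, then some operator $R$ on $X$ satisfies
$$R|_F=I,\qquad \|R\|\le C,\qquad \operatorname{rank}R\le C\dim F.$$
Applied to a finite-dimensional $G\subset X^*$, this gives by reflexivity an operator $R$ on $X$ with the corresponding bounds and $gR=g$ for all $g\in G$.

**(F3)** (Lindenstrauss–Pełczyński, Kwapień; see [P3, Chapter 2].) For an operator $T$ on a finite-dimensional space $E$,
$$\gamma_2(T)=\sup\Bigl\{\|(f_i(Tx_j))\|_{S_1}:\ \sum\|x_j\|^2\le1,\ \sum\|f_i\|^2\le1\Bigr\}.$$
Also, $d(E)=\gamma_2(I_E)$ is the least $K$ such that $\sum\|y_i\|^2\le K^2\sum\|x_j\|^2$ for all finite families with $\sum y_i\otimes y_i=\sum x_j\otimes x_j$.

**(F4)** (Carathéodory's argument; compare [FLM, Lemma 6.1].) A finite family $(x_j)$ in a $k$-dimensional space can be replaced by at most $k^2$ vectors with the same $\sum x_j\otimes x_j$ and no larger $\sum\|x_j\|^2$. The same holds with "no smaller". Indeed, discard zero vectors and optimize $\sum t_j\|x_j\|^2$ at a vertex of the polytope $\{t\ge0:\sum t_jx_j\otimes x_j=\sum x_j\otimes x_j\}$.

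The first lemma is a form of Pisier's logarithmic estimate [P1].

**Lemma 2.1.** Let $w(F)\le W$, $\dim F\le k$ and $0<\theta\le1$. Then $I_F=T+R$ with
$$\gamma_2(T)\le eW(1+\log(1/\theta)),\qquad \nu(R)\le\theta k .$$

*Proof.* Consider the operators $u=\sum c_{ji}f_i\otimes x_j$, where the matrix $c$ is a contraction and $\sum\|x_j\|^2,\sum\|f_i\|^2\le1$. They form a convex symmetric set. By (F3), it is dense in the unit ball of the trace-dual norm $\gamma_2^*$.

The nonzero eigenvalues of such a $u$ are those of $cA$, where $A=(f_i(x_j))$. Order them by decreasing modulus. Weyl's inequality and the Cauchy–Binet formula give
$$|\lambda_r(u)|^r\le\prod_{j\le r}s_j(A)\le\Bigl(\sum_{|I|=|J|=r}(\det A_{IJ})^2\Bigr)^{1/2}\le \frac{W^r}{r!}.$$
Hence $|\lambda_r(u)|\le eW\gamma_2^*(u)/r$ for every operator $u$ on $F$. Use this bound for $r>\theta k$, and $|\lambda_r(u)|\le\|u\|$ otherwise. We get
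$$|\operatorname{tr}u|\le\theta k\|u\|+eW(1+\log(1/\theta))\gamma_2^*(u).$$
The right side is the support function of the compact convex set of admissible sums $T+R$. That set therefore contains $I_F$. ∎

The next lemma is the usual submultiplicativity of type and cotype constants.

**Lemma 2.2.** If $n,k,q$ are positive integers and $n^2\le k^q$, then $d_n(Y)\le d_k(Y)^{2q}$ for every Banach space $Y$.

*Proof.* Put $d=d_k(Y)$. Grouping into $k$ blocks and inducting on $q$ gives
$$d^{-2q}\sum\|x_j\|^2\le\mathbb E\Bigl\|\sum\epsilon_jx_j\Bigr\|^2\le d^{2q}\sum\|x_j\|^2$$
for at most $k^q$ vectors and independent random signs $\epsilon_j$. Conditioning on absolute values gives the same inequalities for standard Gaussian coefficients.

The law of the Gaussian sum depends only on $\sum x_j\otimes x_j$. By (F4), the Gaussian inequalities therefore hold for all finite families in an $n$-dimensional subspace. Now apply the second part of (F3). ∎

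If a square matrix satisfies $A=A'+A''$ with $\operatorname{rank}A'\le h$, then $s_{h+j}(A)\le s_j(A'')$. Consequently
$$\prod_j(1+s_j(A))\le(1+\|A\|)^h\exp\|A''\|_{S_1}.\tag{2}$$
The left side dominates $|\det A|$. By Weyl's inequality it also dominates $|\det(I+UA)|$ for every orthogonal $U$.

**Lemma 2.3.** Suppose that for every large $n$ there is a projection $Q$ on $X$ with $\operatorname{rank}Q\le\sqrt n$, $\|Q\|\le K$ and $d_n(\ker Q)\le K$. Then $X$ is a weak Hilbert space.

*Proof.* Let $A=(f_i(x_j))_{i,j\le n}$, with all vectors and functionals of norm at most one. Split $x_j=Qx_j+(I-Q)x_j$. By (F3) and (2),
$$|\det A|\le(1+n)^{\sqrt n}e^{K(K+1)n}\le e^{(1+K+K^2)n}.$$
For the finitely many remaining $n$, use $|\det A|\le n!$. ∎

## 3. Euclidean subspaces of small codimension

Until Theorem 3.4, let $w(E)\le W$, $\dim E\le N$ and $D=d(E)\ge2$. Fix a Euclidean norm on $E$ with
$$|x|\le\|x\|\le D|x|,$$
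and put $L=eW(1+8\log D)$.

For a random vector $\xi$ in $E$, write $\sigma(\xi)=(\mathbb E\|\xi\|^2)^{1/2}$. Let $\xi^{(m)}=m^{-1/2}\sum_{t\le m}\xi_t$, where the $\xi_t$ are independent copies of $\xi$. Covariances are regarded as operators on $(E,|\cdot|)$.

**Lemma 3.1.** Suppose $\xi$ is symmetric, $\mathbb E|\xi|^2=1$, $\mathbb E|\xi|^4\le3$, and its covariance $\Sigma$ satisfies $\operatorname{tr}\Sigma^2\le1/k$. Then
$$(3L)^{-1}\sigma(\xi)\le\sigma(\xi^{(k)})\le3L\,\sigma(\xi).$$

*Proof.* Fix $x_1,\dots,x_k\in E$ and apply Lemma 2.1 to their span with $\theta=D^{-8}$. This gives $I=T+R$ with $\gamma_2(T)\le L$. In the Euclidean structure,
$$\|R\|_{S_1}\le D\nu(R)\le D^{-7}k,\qquad \|R\|_{S_\infty}\le D(1+L).$$
Therefore $\|R\|_{S_4}\le(1+L)k^{1/4}/D$. Let $u$ map the unit vectors of $\ell_2^k$ to the $x_t$. Hölder's inequality gives
$$D\|Ru\|_{S_2}\le D\|R\|_{S_4}\|u\|_{S_4}\le\Delta:=(1+L)\Bigl(k\sum_{s,t}\langle x_s,x_t\rangle^2\Bigr)^{1/4}.$$

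Put $A=(\sum\|x_t\|^2)^{1/2}$ and $B=(\mathbb E_\epsilon\|\sum\epsilon_tx_t\|^2)^{1/2}$. Split $x_t=Tx_t+Rx_t$, and use the parallelogram law in the Hilbert space through which $T$ factors. The contribution of $R$ to either expression is at most $D\|Ru\|_{S_2}$. Thus
$$A\le LB+\Delta,\qquad B\le LA+\Delta.\tag{3}$$

Now substitute $x_t=\xi_t$. Since
$$\mathbb E\sum_{s,t}\langle\xi_s,\xi_t\rangle^2\le3k+k^2\operatorname{tr}\Sigma^2\le4k,$$
we have $\|\Delta\|_{L_2}\le(1+L)\sqrt{2k}\le2L\sqrt k$. Also $\|A\|_{L_2}=\sqrt k\,\sigma(\xi)$ and, by symmetry, $\|B\|_{L_2}=\sqrt k\,\sigma(\xi^{(k)})$. Both are at least $\sqrt k$. Taking $L_2$ norms in (3) proves the lemma. ∎

**Lemma 3.2 (invariance principle).** There is an absolute constant $C_0\ge1$ with the following property. Let $k,r$ be positive integers with $k^r\ge N^{13}$. Let $\xi,\eta$ be symmetric random vectors with $|\xi|=|\eta|=1$ and the same covariance $\Sigma$, where $\operatorname{tr}\Sigma^2\le1/k$. Then
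$$\sigma(\eta)\le C_0(3L)^{2r}\sigma(\xi).$$

*Proof.* For every $m$ we have $\mathbb E|\xi^{(m)}|^4\le3$, because only terms with paired indices survive in the expansion. So Lemma 3.1 applies successively to $\xi,\xi^{(k)},\xi^{(k^2)},\dots$. Taking $m=k^r$, we see that $\sigma(\xi^{(m)})$ and $\sigma(\xi)$ agree within a factor $(3L)^r$. The same holds for $\eta$. It remains to show that $\sigma(\eta^{(m)})\le C_0\sigma(\xi^{(m)})$.

We use Lindeberg's replacement method. Let $\Gamma$ be an independent standard Gaussian vector in $E$, and put
$$\delta=N^{-3/2},\qquad \Phi(x)=\mathbb E\|x+\delta\Gamma\|^2 .$$
Since $D\le N$, we have $\sigma(\delta\Gamma)\le1$. For $|v|=1$ and $g=\langle\Gamma,v\rangle$, differentiating the Gaussian density gives
$$|\partial_v^3\Phi(x)|=\delta^{-3}\bigl|\mathbb E\bigl[\|x+\delta\Gamma\|^2(g^3-3g)\bigr]\bigr|\le CN^{13/2}(1+|x|^2),$$
with $C$ absolute.

Replace the summands $\xi_t/\sqrt m$ by $\eta_t/\sqrt m$ one at a time. At each step, expand $\Phi$ about the sum $z$ of the other summands. The terms of order at most two have equal expectations, and $\mathbb E|z|^2\le1$. Summing the remainders gives
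$$|\mathbb E\Phi(\xi^{(m)})-\mathbb E\Phi(\eta^{(m)})|\le C'N^{13/2}m^{-1/2}\le C'.$$
Hence $\sigma(\eta^{(m)})\le\sigma(\xi^{(m)})+2+\sqrt{C'}$. This suffices, since $\sigma(\xi^{(m)})\ge1$. ∎

**Proposition 3.3.** If $k^r\ge N^{13}$, then $E$ has a subspace $Y$ of codimension at most $k$ with $d(Y)\le C_0(3L)^{2r}$.

*Proof.* Put $K=C_0(3L)^{2r}$. Call $(\xi,\eta)$ a *bad pair* if $\xi,\eta$ are symmetric, finitely valued random vectors on the Euclidean unit sphere, with the same covariance and
$$\mathbb E\|\eta\|^2>K^2\,\mathbb E\|\xi\|^2 .$$

Every subspace $Y$ with $d(Y)>K$ carries a bad pair. To see this, take families $(x_j),(y_i)$ of nonzero vectors in $Y$ that violate the inequality in (F3). Scale them so that $\sum|x_j|^2=\sum|y_i|^2=1$. Let $\xi=\pm x_j/|x_j|$ with probability $|x_j|^2/2$ each, and define $\eta$ likewise.

Let $\mathcal C$ be the set of covariances of bad pairs. If it is empty, take $Y=E$. Otherwise $\mathcal C$ is convex, because mixtures of bad pairs are bad. By Lemma 3.2, $\operatorname{tr}\Sigma^2>1/k$ on $\mathcal C$.

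Let $\Sigma_0$ be the point of $\overline{\mathcal C}$ of least Hilbert–Schmidt norm. It is positive semidefinite, has trace one, and satisfies
$$\operatorname{tr}(\Sigma_0\Sigma)\ge\operatorname{tr}\Sigma_0^2\ge1/k\qquad(\Sigma\in\mathcal C).$$
Let $Y$ be spanned by the eigenvectors of $\Sigma_0$ with eigenvalue less than $1/k$. Its codimension is at most $k$. A trace-one covariance $\Sigma$ supported on $Y$ has $\operatorname{tr}(\Sigma_0\Sigma)<1/k$. So $Y$ carries no bad pair, and $d(Y)\le K$. ∎

**Theorem 3.4.** For every $W$ and $\varepsilon>0$ there is $K$ such that every $N$-dimensional space $E$ with $w(E)\le W$ has a subspace $Y$ of codimension at most $N^\varepsilon$ with $d(Y)\le K$.

*Proof.* Put $k=\lceil N^{\varepsilon/2}\rceil$ and $r=\lceil26/\varepsilon\rceil$. Choose $D_0=D_0(W,\varepsilon)\ge2$ such that
$$C_0\bigl(3eW(1+8\log D)\bigr)^{2r}\le D/2\qquad\text{for }D\ge D_0 .$$
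While the distance to Euclidean space exceeds $D_0$, Proposition 3.3 halves it at a cost of at most $k$ dimensions. There are at most $\log_2N$ steps. The total codimension is at most $k\log_2N$, which is at most $N^\varepsilon$ for $N\ge N_0(\varepsilon)$. For smaller $N$, take $Y=E$. ∎

## 4. A polynomial bound in the asymptotically Hilbertian property

In §§4–5 we assume $w(X)\le W$. Constants depend only on $W$ unless stated otherwise.

**Theorem 4.1.** There is $K$ such that, for every integer $n\ge8$, $X$ has a closed subspace $Y_n$ of codimension at most $n$ with $d_{n^4}(Y_n)\le K$.

*Proof.* We first find $K_1$ such that, for each $k$, some closed subspace $Y$ of codimension at most $k^3$ has $d_k(Y)\le K_1$. Suppose this fails for given $k$ and $K_1$. We shall bound $K_1$.

By (F3), (F4) and Hahn–Banach, we can choose successively, for $s=1,\dots,k$, a subspace $E_s$ of dimension at most $k$, vectors $x_{s,j}\in E_s$ and functionals $f_{s,i}\in X^*$, with $i,j\le k^2$, such that:

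- $\sum_j\|x_{s,j}\|^2\le1$ and $\sum_i\|f_{s,i}\|^2\le1$;
- the matrix $A_s=(f_{s,i}(x_{s,j}))_{i,j}$ has $\|A_s\|_{S_1}>K_1$;
- all functionals chosen before step $s$ vanish on $E_s$.

The full matrix $A=(f_{s,i}(x_{t,j}))$ is block triangular. We have $\|A\|\le k$ and $\|A_s\|\le1$. Choose orthogonal $U_s$ with $U_sA_s$ positive semidefinite, and let $U=\bigoplus U_s$. Since $1+x\ge2^x$ on $[0,1]$,
$$\det(I+UA)=\prod_s\det(I+U_sA_s)\ge2^{kK_1}.\tag{4}$$

The space $E=\sum E_s$ has dimension at most $k^2$. By Theorem 3.4 it has a subspace $Z$ of codimension at most $\sqrt k$ with $d(Z)\le C$. Apply (F2) to $Z^\perp\subset E^*$. We get an operator $R$ on $E$ of norm at most $C$ and rank at most $C\sqrt k$ such that $T=I-R$ maps into $Z$. In particular $\gamma_2(T)\le C'$.

Split $A$ according to $I=R+T$. By (F3) and (2),
$$\det(I+UA)\le(1+k)^{C\sqrt k}e^{C'k}\le e^{(C+C')k}.$$
Comparison with (4) bounds $K_1$ in terms of $W$, as required.

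Finally, take $k=\lfloor n^{1/3}\rfloor\ge2$. Then $k^3\le n\le k^6$, and Lemma 2.2 turns the bound on $d_k(Y)$ into a bound on $d_{n^4}(Y)$. ∎

## 5. Projections and bases

The next proof uses the familiar device of completing an operator to a projection by adjoining a copy of the range of $R-R^2$ (compare [CK]). Theorem 4.1 makes that range Euclidean, so the copy can be found inside $X$.

**Proposition 5.1.** There is $C_1$ with the following property. If $F\subset X$ and $G\subset X^*$ have dimension at most $n$, then there is a projection $P$ on $X$ with
$$\|P\|\le C_1,\qquad\operatorname{rank}P\le C_1n,\qquad P|_F=I,\qquad gP=g\quad(g\in G).$$

*Proof.* We may assume that $n$ exceeds any prescribed constant depending on $W$. Replace $G$ by $G+Y_n^\perp$. By (F2), choose $R_1$ fixing $F$ and $R_2$ with $gR_2=g$ on $G$. Define $R$ by $I-R=(I-R_2)(I-R_1)$. Then
$$R|_F=I,\qquad gR=g\ \ (g\in G),\qquad\|R\|\le C,\qquad\operatorname{rank}R\le Cn\le n^4 .$$
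The space $Z=(R-R^2)X$ is annihilated by $G$. Hence $Z\subset Y_n$ and $d(Z)\le K$.

Use (F2) again to choose $R'$ of bounded norm and rank $O(n)$ with $R'R=R$. The subspace $\ker R\cap\ker R'$ has codimension $O(n)$. If $\dim X\le C'n$, for a sufficiently large constant $C'$, take $P=I$.

Otherwise, (F1) gives a subspace of $\ker R\cap\ker R'$ that has dimension $\dim Z$, is uniformly Euclidean, and is uniformly complemented in $X$. So there are uniformly bounded maps
$$a:Z\to\ker R\cap\ker R',\qquad b_0:X\to Z,\qquad b_0a=I_Z.$$
Put $b=b_0(I-R')$. Then
$$ba=I_Z,\qquad Ra=0,\qquad bR=0 .$$

We have $Z\subset RX$, and $I-R$ maps $RX$ into $Z$. We may therefore define
$$S=R+b:X\to RX,\qquad S'=I+a(I-R):RX\to X .$$
For $y\in RX$, the three identities above give $SS'y=Ry+(I-R)y=y$. Thus $P=S'S$ is a projection of bounded norm, with the same rank as $R$.

Both $S$ and $S'$ fix $F$. For $g\in G$ we have $ga=gRa=0$ and $gb=0$, so $gP=gR=g$. ∎

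**Proof of Theorem A.** Let $(z_j)$ be dense in $X$. Fix an integer $n_1\ge2C_1+8$, and put $n_{j+1}=n_j^2$ and $P_0=0$.

Suppose $P_{j-1}$ has been chosen, with rank less than $n_j$. Take a subspace $F$ of dimension $\min(n_j,\dim X)$ containing $P_{j-1}X$ and $z_j$. Put $G=P_{j-1}^*X^*+Y_{n_j}^\perp$. Proposition 5.1 gives a projection $P_j$ of norm at most $C_1$, whose rank $m_j$ satisfies
$$\min(n_j,\dim X)\le m_j\le2C_1n_j<n_{j+1}.\tag{5}$$
By the choice of $F$ and $G$,
$$P_jP_{j-1}=P_{j-1}P_j=P_{j-1},\qquad\ker P_j\subset Y_{n_j}.$$

The $P_j$ converge strongly to the identity. So the spaces $E_j=(P_j-P_{j-1})X$ form a finite-dimensional decomposition with constant at most $C_1$. It terminates if $\dim X<\infty$.

For $j\ge2$, the space $E_j$ lies in $Y_{n_{j-1}}$ and has dimension less than $n_{j+1}=n_{j-1}^4$. Hence $d(E_j)\le K$. Since $\dim E_1<n_2$, the same holds for $j=1$ after enlarging $K$.

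In each $E_j$, take an orthonormal basis for a Euclidean norm realizing $d(E_j)$. Concatenating these bases gives a basis of $X$ with constant at most $C_1+2C_1K$.

It remains to check (1). If $m_j\le n<m_{j+1}$ with $j\ge1$, then the tail after $e_n$ lies in $Y_{n_j}$, and $n<n_j^4$. So Theorem 4.1 applies. For $n<m_1$, use John's bound. ∎

**Proof of Corollary B.** Theorem A gives $1\Rightarrow2$ and $1\Rightarrow4$. The implication $2\Rightarrow3$ is trivial, and $3\Rightarrow1$ is the theorem of [MT] quoted in §1.

For $4\Rightarrow1$, let $Q$ be the partial sum projection of rank $k=\lfloor\sqrt n\rfloor\ge2$. Since $n\le k^4$, Lemma 2.2 bounds $d_n(\ker Q)$ independently of $n$. Apply Lemma 2.3. ∎

**Proof of Theorem C.** Let $V\subset X$ satisfy $n\le\dim V\le C_1n$, and give $V$ a basis as in Theorem A. Let $Q$ be its partial sum projection of rank $k=\lfloor n^\varepsilon\rfloor$. Then $d(\ker Q)\le K(W,\varepsilon)$. This follows from (1) and Lemma 2.2 if $k\ge2$, and from John's bound if $k=1$. Taking $V=E$ proves (a).

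For (b), take $V=PX$, where $P$ is given by Proposition 5.1 with $F=E$. There is a projection $\Pi$ from $\ker Q$ onto $(I-Q)E$ of norm at most $d(\ker Q)$. Then $(Q+\Pi(I-Q))P$ is a projection of bounded norm onto $QV\oplus(I-Q)E$. This space contains $E$ and has dimension at most $k+n$. ∎

**Proof of Theorem D(a).** Every space finitely representable in $X$ has $w\le W$ and is therefore reflexive. So $X$ is superreflexive. By the Gurarii–James theorem [J], there are $1<p\le2\le q<\infty$ and $C$, depending on $X$, such that
$$C^{-1}\Bigl(\sum\|x_j\|^q\Bigr)^{1/q}\le\Bigl\|\sum x_j\Bigr\|\le C\Bigl(\sum\|x_j\|^p\Bigr)^{1/p}$$
for every finite basic sequence in $X$ with basis constant at most $C_1$.

Let $E\subset X$ have dimension $n$. The proof of Theorem A decomposes $E$, with constant $C_1$, into uniformly Euclidean blocks. By (5), there are $J=O(\log\log n)$ blocks. Comparing $E$ with their $\ell_2$-sum gives $d(E)=O(J^{1/p-1/q})$, and $1/p-1/q<1$. ∎

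## 6. Sharpness: proof of Theorem D(b)

Fix $0<\alpha<1$. In this section constants, including those implicit in $\asymp$, depend only on $\alpha$.

We place Babenko's conditional basis of Hilbert space along many almost orthogonal families of vectors. As in the Kalton–Peck construction, the Hilbert norm used to measure a vector depends on the sizes of its coefficients.

### 6.1. Ingredients

For a finitely supported real sequence $c$, put
$$\|c\|_*^2=\int_{-\pi}^{\pi}\Bigl|\sum_jc_je^{\mathrm ij\theta}\Bigr|^2\omega(\theta)\,d\theta,$$
where $\omega$ is the probability density proportional to $|\cot(\theta/2)|^\alpha$. The unit vectors have norm one. Since $\omega$ is an $A_2$ weight, coordinate projections onto intervals are uniformly bounded [HMW].

On an interval of $\ell$ integers, let $c_j^+=1$ and $c_j^-=(-1)^j$, and let both vanish elsewhere. Then
$$\|c^+\|_*^2\ge C^{-1}\ell^{1+\alpha},\qquad\|c^-\|_*^2\le C\ell^{1-\alpha}.\tag{6}$$
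For the first bound, integrate over $|\theta|\le1/\ell$. The second norm squared is at most $C\int_{-\pi}^{\pi}\min(\ell^2,\theta^{-2})|\tan(\theta/2)|^\alpha\,d\theta$, which gives the second bound.

From now on put $n_j=2^{2^j}$. Let $J$ be large, and call the integers $J+1,\dots,2J$ *levels*. Set
$$h_j=n_j^{11},\qquad H_j=\ell_2^{h_j},\qquad H=\bigoplus_{j=J+1}^{2J}H_j,\qquad N=\dim H\le n_{2J}^{12},\qquad M=N^3 .$$
Write $|\cdot|$ for Euclidean norms.

Choose independent uniform sign vectors $\zeta_1,\dots,\zeta_M\in\{\pm1\}^N$. Let $v_{ij}\in H_j$ be the $j$-th block of $\zeta_i$, divided by $\sqrt{h_j}$. With positive probability,
$$|\langle v_{ij},v_{i'j}\rangle|\le n_j^{-5}\quad(i\ne i'),\qquad \tfrac12I\le\frac1M\sum_i\zeta_i\otimes\zeta_i\le2I.\tag{7}$$
Indeed, by Hoeffding's inequality the first condition fails with probability at most $2JM^2e^{-n_{J+1}/2}=o(1)$. For the second, the expected squared Hilbert–Schmidt distance of the average from $I$ is at most $N^2/M=o(1)$. Fix such vectors.

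Bounding the row sums of the Gram matrix gives
$$\sum_{(i,j)\in\mathcal S}\langle y,v_{ij}\rangle^2\le(1+1/J)|y|^2\qquad(y\in H)\tag{8}$$
whenever $\mathcal S$ contains at most $2n_j^4$ pairs at each level $j$.

### 6.2. A family of Hilbert norms

A *profile* is a map $t:\{1,\dots,M\}\to\{J+1,\dots,2J+1\}$. It is *$\lambda$-sparse* if $\#\{i:t(i)\le j\}\le\lambda n_j^4$ for every level $j$. For a 2-sparse profile $t$ and $y\in H$, define
$$b_i=\bigl(\langle y,v_{ij}\rangle\mathbf 1_{j\ge t(i)}\bigr)_j,$$
$$r_t(y)=(1+2/J)|y|^2-\sum_i|b_i|^2,\qquad q_t(y)=r_t(y)+\sum_i\|b_i\|_*^2 .$$
Both $r_t$ and $q_t$ are quadratic forms. By (8) and $\|b_i\|_*\le\sqrt J\,|b_i|$,
$$|y|^2/J\le r_t(y)\le q_t(y)\le2J|y|^2.\tag{9}$$

For $y\ne0$, let $j_0(y)$ be the first level at which $y$ is nonzero. Say that $t$ *resolves* $y$ if
$$|\langle y,v_{ij}\rangle|\le|y|/n_s\qquad\text{whenever } j_0(y)\le s\le j\text{ and }s<t(i).$$
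Every profile resolves $0$.

**Lemma 6.1.** Let $l$ be a level, and let $Z\subset\bigoplus_{j\ge l}H_j$ have dimension at most $n_l$. Then a single 1-sparse profile resolves every vector of $Z$.

*Proof.* Let $P_Z$ be the orthogonal projection onto $Z$. Define $t(i)$ to be the least level $s\ge l$ such that $|P_Zv_{ij}|>1/n_s$ for some $j\ge s$. If there is none, put $t(i)=2J+1$. This profile resolves every vector of $Z$.

For fixed $s\ge l$, there are fewer than $2n_s^3$ pairs $(i,j)$ with $j\ge s$ and $|P_Zv_{ij}|>1/n_s$. Otherwise, choose exactly $2n_s^3$ of them and sum (8) over an orthonormal basis of $Z$. This gives $2n_s<2\dim Z$, a contradiction. Therefore
$$\#\{i:t(i)\le j\}\le\sum_{s=l}^j2n_s^3\le n_j^4.\qquad∎$$

**Lemma 6.2.** If the 1-sparse profiles $t'$ and $t''$ both resolve $y$, then $q_{t'}(y)\asymp q_{t''}(y)$.

*Proof.* Assume $y\neq0$. Replacing each profile by its maximum with $j_0(y)$ preserves the hypotheses and the two values. Then $t=\min(t',t'')$ is 2-sparse and $t\ge j_0(y)$. By symmetry it suffices to prove $q_t(y)\asymp q_{t'}(y)$.

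Define norms on sequences by
$$|c|_s^2=\sum_{j<s}c_j^2+\|c\,\mathbf 1_{j\ge s}\|_*^2 .$$
They satisfy $|c|_s\asymp|c|_{s+1}$ and $|c|_s\le\sum_j|c_j|$. With the $b_i$ defined using $t$, we have
$$q_t(y)=r_t(y)+\sum_i|b_i|_{t(i)}^2,\qquad q_{t'}(y)=r_t(y)+\sum_i|b_i|_{t'(i)}^2 .$$

Put $s(i)=\min(t(i)+2,t'(i))$, so that $|b_i|_{t(i)}\asymp|b_i|_{s(i)}$. Suppose $s(i)<t'(i)$. Since $t'$ resolves $y$, the entries of $b_i$ at levels $j\ge s(i)$ have modulus at most $|y|/n_{t(i)+2}=|y|\,n_{t(i)}^{-4}$. The norms $|\cdot|_{s(i)}$ and $|\cdot|_{t'(i)}$ agree on sequences supported below $s(i)$. Hence
$$\bigl|\,|b_i|_{s(i)}-|b_i|_{t'(i)}\bigr|\le2J|y|\,n_{t(i)}^{-4}.$$
By 2-sparsity, the squares of these errors sum to at most
$$8J^2|y|^2\sum_{j>J}n_j^{-4}\le|y|^2/J\le r_t(y).$$
The errors are thus absorbed by the common term $r_t(y)$. ∎

### 6.3. The space $X_J$

Let $\rho(y)$ be the minimum of $q_t(y)^{1/2}$ over the 1-sparse profiles resolving $y$. Such profiles exist by Lemma 6.1, and $\rho$ is absolutely homogeneous. Let $X_J$ be $H$ normed by the gauge $\|\cdot\|$ of $\operatorname{conv}\{\rho\le1\}$. We claim that
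$$\|y\|^2\le q_t(y)\le C\|y\|^2\qquad\text{whenever a 1-sparse $t$ resolves }y.\tag{10}$$

By Lemma 6.2, it suffices to bound $\rho$ on this convex hull. We use Maurey's sampling argument. Vectors with $\rho\le1$ have Euclidean norm at most $\sqrt J$. Sampling $m=2J^2$ terms independently from a convex combination $y$ therefore gives
$$y=\frac1m\sum_{k\le m}y_k+z,\qquad\rho(y_k)\le1,\qquad|z|\le\sqrt{J/m}.$$
By (9), $\rho(z)\le1$. Since $m+1\le n_{J+1}$, a single 1-sparse profile $t$ resolves the span of $z$ and the $y_k$. Lemma 6.2 and the triangle inequality for $q_t^{1/2}$ give $\rho(y)\le C$. This proves (10).

We record three consequences.

**(i)** *Every subspace of $\bigoplus_{j\ge l}H_j$ of dimension at most $n_l$ has $d\le C$ in $X_J$.* This follows from Lemma 6.1 and (10).

**(ii)** *The coordinate projections onto $\bigoplus_{j\ge l}H_j$ have norm at most $C$ on $X_J$.* Choose one profile resolving both $y$ and its projection $y'$. The form $r_t$ is a sum of nonnegative forms on the separate levels, and interval projections are bounded for $\|\cdot\|_*$. Hence $q_t(y')\le Cq_t(y)$, and (10) applies.

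**(iii)** *The vector $x_i(c)=\sum_jc_jv_{ij}$ satisfies $\|x_i(c)\|^2\asymp\|c\|_*^2+2|c|^2/J$.* By (7), it is resolved by the profile with $t(i)=J+1$ and $t(i')=2J+1$ for $i'\ne i$. The right side is exactly $q_t(x_i(c))$.

**Lemma 6.3.** Let $1\le\ell\le J$. Every subspace $Y\subset X_J$ of codimension at most $n_{2J-\ell}$ has $d(Y)\ge C^{-1}\ell^\alpha$.

*Proof.* Take $c^\pm$ as in (6), supported on the last $\ell$ levels, and put $x_i^\pm=x_i(c^\pm)$. By (iii),
$$\|x_i^+\|^2\ge C^{-1}\ell^{1+\alpha},\qquad\|x_i^-\|^2\le C\ell^{1-\alpha}.$$
By (7), both covariances $M^{-1}\sum_ix_i^\pm\otimes x_i^\pm$ lie between $\Lambda/2$ and $2\Lambda$, where $\Lambda$ equals $h_j^{-1}I$ on the last $\ell$ levels and zero on the others.

Let $\Pi$ be the orthogonal projection onto $Y$. By (9) and (10),
$$\frac1M\sum_i\|(I-\Pi)x_i^\pm\|^2\le\frac{4J\,n_{2J-\ell}}{h_{2J-\ell+1}}\le\frac{4J}{n_J}=o(1).$$
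The covariance of the vectors $\Pi x_i^+$ is at most four times that of the vectors $\Pi x_i^-$. Using a Euclidean norm that realizes $d(Y)$, we obtain
$$\sum_i\|\Pi x_i^+\|^2\le4\,d(Y)^2\sum_i\|\Pi x_i^-\|^2 .$$
For large $J$, the three displays give $d(Y)^2\ge C^{-1}\ell^{2\alpha}$. ∎

### 6.4. The infinite-dimensional space

Let $X$ be the $\ell_2$-sum of the spaces $X_J$ over all sufficiently large powers of two $J$. Every large integer is a level of exactly one summand.

Let $Q_l$ be the projection of $X$ onto the levels below $l$. By (ii), $\|Q_l\|\le C$. Its rank is at most $n_{l-1}^{12}=n_l^6$. Any subspace of $\ker Q_l$ lies in the $\ell_2$-sum of its projections to the summands. So (i) gives $d_{n_l}(\ker Q_l)\le C$, and Lemma 2.2 then gives $d_{n_l^{24}}(\ker Q_l)\le C'$.

For each large $n$, choose $l$ with $n_l^{12}\le n<n_l^{24}$. The projection $Q_l$ satisfies the hypotheses of Lemma 2.3. Hence $X$ is a weak Hilbert space.

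Given a large $n$, let $J$ be the largest power of two with $n_{2J}^{12}\le n$. Then $\dim X_J\le n$ and $\log\log n\le CJ$. Lemma 6.3 with $\ell=J$ gives
$$d_n(X)\ge d(X_J)\ge C^{-1}(\log\log n)^\alpha .$$

Finally, fix $\ell$. We have $n_{2J-\ell}\ge(\dim X_J)^{2^{-\ell}/12}$. If $h(n)=n^{o(1)}$, Lemma 6.3 therefore shows that, for all large $J$, every subspace of $X_J$ of codimension $O(h(\dim X_J))$ has $d\ge C^{-1}\ell^\alpha$. Since $\ell$ is arbitrary, $X$ is not $h$-Hilbertian. ∎
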